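\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bz}{\mathbf{0}}
\DeclareMathOperator{\End}{End}

\begin{document}
\title{Tverberg graphs and the strong chromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be a prime power, and let $H$ be a graph of maximum degree $\Delta$ on the vertices of a $(d+1)(q-1)$-simplex. We show that if $q>2\Delta$, then every continuous map from the simplex to $\R^d$ has a Tverberg partition that is a proper $q$-coloring of $H$. This proves a conjecture of Engstr\"om and Nor\'en with the optimal constant. It follows that the strong coloring conjecture holds whenever $2\Delta+1$ is a prime power, and asymptotically for all $\Delta$. We also show that the minimum number of Tverberg partitions is $((q-1)!)^{(1-o(1))d}$.
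\end{abstract}

\maketitle

\section{Introduction}

Let $q=p^k$ be a prime power, let $d\ge1$, and let $\sigma$ be a simplex with
$$N=(d+1)(q-1)+1$$
vertices. The topological Tverberg theorem \cite{BSS,Oz,Vo} says that every continuous map $f:\sigma\to\R^d$ has a \textit{Tverberg partition}. This is a partition of the vertices into $q$ parts such that the images of the faces spanned by the parts have a common point. A graph $H$ on the vertices of $\sigma$ is a \textit{Tverberg graph} if every such $f$ has a Tverberg partition whose parts are independent in $H$. Our subject is the following conjecture from \cite{EN}.

\begin{conjecture}\label{conj}
There is an absolute constant $c$ such that a graph of maximum degree $\Delta$ is a Tverberg graph whenever $q>c\Delta$.
\end{conjecture}

Sch\"oneborn and Ziegler \cite{SZ} treated a single edge, and Hell \cite{He2} treated disjoint unions of paths, cycles, small stars and small cliques. For prime $q$, Blagojevi\'c, Matschke and Ziegler \cite{BMZ} treated disjoint cliques of size at most $q-1$. For general graphs, Engstr\"om \cite{En} showed that $q>\Delta(\Delta+1)$ suffices, and Engstr\"om and Nor\'en \cite{EN} proved a fixed-parameter version of the conjecture. We prove the conjecture in full.

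\begin{theorem}\label{main}
Let $H$ be a graph on the vertices of $\sigma$. Suppose that every subgraph $H'$ with at least one edge has an edge $uv$ with
$$\deg_{H'}u+\deg_{H'}v\le q-1.$$
Then $H$ is a Tverberg graph. In particular, Conjecture \ref{conj} holds with $c=2$.
\end{theorem}

The bound is optimal for every $q$ and $d$. Indeed, a graph containing $K_{a,b}$ with $a+b=q$ and $a,b\ge1$ is never a Tverberg graph (Proposition \ref{clusters}).

Theorem \ref{main} bears on an older problem. A graph is \textit{strongly $m$-colorable} if, for every partition of its vertices into sets of size at most $m$, it has a proper $m$-coloring that is injective on each set. The least such $m$ is the \textit{strong chromatic number} \cite{Al,Fe}. The strong coloring conjecture (see \cite{ABZ}) asserts that it is at most $2\Delta$, and $K_{\Delta,\Delta}$ shows that this would be sharp. The best general bounds known to us are Haxell's $3\Delta-1$ and $(11/4+o(1))\Delta$ \cite{Ha1,Ha2}. A fractional version is proved in \cite{ABZ}, and an asymptotic version for dense graphs in \cite{LS}. To our knowledge even the case $\Delta=2$ has remained open; see \cite{MP}.

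\begin{corollary}\label{strong}
A graph of maximum degree $\Delta$ is strongly $(q-1)$-colorable for every prime power $q>2\Delta$. Hence the strong coloring conjecture holds whenever $2\Delta+1$ is a prime power, and in particular for $\Delta\le6$. For all $\Delta$, the strong chromatic number is at most $2\Delta+O(\Delta^{0.525})$.
\end{corollary}

The same method counts partitions. Sierksma conjectured that an affine map has at least $((q-1)!)^d$ Tverberg partitions, and this number is attained. For continuous maps the best lower bound known to us is
$$\frac{1}{(q-1)!}\Big(\frac{q}{k+1}\Big)^{\lceil (N-1)/2\rceil},$$
due to Vu\v{c}i\'c and \v{Z}ivaljevi\'c \cite{VZ} for $k=1$ and to Hell \cite{He1} in general. For large $q$ and $d$ this is roughly the square root of the conjectured value.

\begin{theorem}\label{count}
Put $\kappa=\lfloor p/2\rfloor p^{k-1}$ and $\beta=\sin(\pi\kappa/q)/\sin(\pi/q)$, so that $\beta>q/4$. Every continuous map $f:\sigma\to\R^d$ has at least $\beta^{N-2}/q!$ Tverberg partitions. Hence the minimum number is $((q-1)!)^{(1-o(1))d}$ as $q\to\infty$, uniformly in $d$.
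\end{theorem}

The plan of the proofs resembles that of Cho and Kim \cite{CK}. They choose an equivariant class that vanishes at prescribed fixed points of a circle action, insert it into the localization formula, and reach a contradiction by positivity. Here the Tverberg partitions take the place of the fixed points, and the classes are polynomials in the colors of the vertices. Positivity is replaced by a splitting property of $SL_2$-modules in characteristic $p$. For Theorem \ref{main} the class is the graph polynomial, familiar from \cite{AT,FS}. For Theorem \ref{count} it is found by counting dimensions, as in \cite{CK}. Polynomials evaluated at intersection points also appear in the recent proof of the Harary--Hill conjecture \cite{OA}.

The method needs $q$ to be a prime power. We do not prove the exact strong coloring conjecture for the remaining values of $\Delta$; for $\Delta=7$ we get $15$ colors instead of $14$. Nor do we obtain Sierksma's exact number.

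\section{Equivariant cohomology}

This section sets up the cohomology that we use and proves a localization theorem for Tverberg partitions. See \cite{Be} for the standard facts on group cohomology.

Let $G$ be the additive group of $\F_q$, and let $\K$ be the algebraic closure of $\F_q$. All $G$-modules are vector spaces over $\K$. Since $G$ is a $p$-group, free, projective and injective modules coincide. The tensor product of a free module with any module is free. For a $G$-module $M$, a \textit{norm} is an element of the form $\sum_{g\in G}gm$. The Tate cohomology $\widehat H^i(G;M)$ equals $H^i(G;M)$ for $i\ge1$, and $\widehat H^0(G;M)$ is $M^G$ modulo the norms.

Let $W=\R[G]/\R$ be the reduced regular representation, and let $e\in H^{q-1}(G;\K)$ be its Euler class. If $p=2$, then $W$ is the sum of the real lines indexed by the nonzero homomorphisms $\chi:G\to\Z/p$. If $p$ is odd, it is a sum of complex lines, one for each pair $\pm\chi$. So, up to sign, $e$ is a product of classes $t_\chi$, where $t_\chi$ is the pull-back under $\chi$ of a generator of $H^1(\Z/2)$ or of $H^2(\Z/p)$, respectively. The next statement is the periodicity argument used in Chouinard's theorem \cite{Ch}.

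\begin{proposition}\label{periodic}
Let $M$ be a $G$-module that is free over every subgroup of index $p$. If $\alpha\in M^G$ and $e^j\cdot\alpha=0$ in $H^*(G;M)$ for some $j\ge1$, then $\alpha$ is a norm.
\end{proposition}

\begin{proof}
Let $G'=\ker\chi$. Up to a nonzero scalar, $t_\chi$ is the class of an extension
$$0\to\K\to\K[G/G']\to\K\to0\qquad\text{or}\qquad 0\to\K\to\K[G/G']\to\K[G/G']\to\K\to0.$$
Tensor it with $M$. The middle terms become modules induced from a free $G'$-module, so they are free. The connecting maps in Tate cohomology are therefore bijective. Thus multiplication by each $t_\chi$, and hence by $e^j$, is bijective on $\widehat H^*(G;M)$. So $\alpha$ is zero in $\widehat H^0(G;M)$.
\end{proof}

Let $P_a$ be the space of polynomials over $\K$ of degree at most $a$ in one variable, with $G$ acting by translation. For $a\le q-1$ it embeds in the module $R$ of all functions $G\to\K$, which is free of rank one. Number the vertices of $\sigma$ by $1,\dots,N$. For $\ba=(a_1,\dots,a_N)$ with $0\le a_v\le q-1$, put
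$$P_\ba=P_{a_1}\otimes\cdots\otimes P_{a_N}.$$
Its elements are the polynomials in $x_1,\dots,x_N$ of degree at most $a_v$ in each $x_v$. We evaluate them at \textit{colorings} $\gamma\in G^N$. A \textit{Tverberg coloring} for $f$ is a coloring whose $q$ color classes form a Tverberg partition. The group $G$ acts freely on the Tverberg colorings by adding a constant to all colors.

\begin{theorem}[Localization]\label{localization}
Let $f:\sigma\to\R^d$ be continuous, and let $\alpha\in P_\ba$ be $G$-invariant. If $\alpha$ vanishes at every Tverberg coloring for $f$, then
$$e^{d+1}\cdot\alpha=0\quad\text{in } H^{N-1}(G;P_\ba).$$
\end{theorem}

\begin{proof}
Let $J$ be the $N$-fold join of the discrete set $G$. It is a free $G$-complex of dimension $N-1$, and its facets are the colorings. It is $(N-2)$-connected, so we may take it as the $(N-1)$-skeleton of $EG$.

We first represent $e^{d+1}$ by a cochain supported on Tverberg colorings, using the usual test map \cite{Ma,VZ}. Write a point of $J$ as a formal convex combination $y=\sum_{g\in G}\lambda_gy_g$, where the points $y_g$ lie in pairwise disjoint faces of $\sigma$. Let $\Phi(y)$ be the image of
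$$\big(\lambda_g,\ \lambda_gf(y_g)\big)_{g\in G}\in\R[G]\otimes\R^{d+1}$$
in $W^{\oplus(d+1)}$, where an entry with $\lambda_g=0$ is zero. The map $\Phi$ is continuous and equivariant. If $\Phi(y)=0$, then all $\lambda_g$ equal $1/q$ and all $f(y_g)$ coincide. So every facet containing $y$ is a Tverberg coloring.

Let $J_0$ be the union of the closed facets that are not Tverberg colorings, and let $J_1$ be the union of $J_0$ and the $(N-2)$-skeleton. The map $\Phi$ has no zero on $J_0$. The action is free and $W^{\oplus(d+1)}\setminus\{0\}\simeq S^{N-2}$ is $(N-3)$-connected, so $\Phi|_{J_0}$ extends to an equivariant map on $J_1$ with no zero. The Euler class $e^{d+1}$ therefore vanishes on $J_1/G$, and its restriction to $J/G$ comes from $H^{N-1}(J/G,J_1/G;\K)$. Hence $e^{d+1}$ is represented by an invariant cochain
$$\omega:G^N\to\K$$
that is supported on the Tverberg colorings.

Next we compute the product with $\alpha$. Regard the inclusion $P_a\to R$ as a complex in degrees $0$ and $1$, and form the tensor product
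$$C(\ba)=\bigotimes_{v=1}^N\,(P_{a_v}\to R).$$
By the K\"unneth formula, $C(\ba)$ is exact in degrees below $N$. Its term in degree $0$ is $P_\ba$. Each term of positive degree is free, since each of its summands has a factor $R$. Thus
$$0\to P_\ba\to C^1(\ba)\to\cdots\to C^N(\ba)=R^{\otimes N}$$
is the beginning of an injective resolution of $P_\ba$, in which $C^N(\ba)$ is the term of cohomological degree $N-1$. For $\ba=\bz$ it is the augmented cochain complex of $J$.

Multiplication of functions gives a chain map $(P_0\to R)\otimes P_a\to(P_a\to R)$. Taking the tensor product over all vertices gives an equivariant chain map $C(\bz)\otimes P_\ba\to C(\ba)$. Since $\alpha$ is invariant, inserting it gives an equivariant chain map
$$C(\bz)\to C(\ba).$$
In degree $0$ this map sends $1$ to $\alpha$. In degree $N$ it multiplies a function on $G^N$ pointwise by $\alpha$. It extends to a map of full injective resolutions, and so it computes the map $H^{N-1}(G;\K)\to H^{N-1}(G;P_\ba)$ given by the product with $\alpha$. Therefore $e^{d+1}\cdot\alpha$ is represented by the function $\omega\alpha$. This function is zero, because $\alpha$ vanishes on the support of $\omega$.
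\end{proof}

\section{Main theorem}

To apply Theorem \ref{localization} we need invariants that are not annihilated by $e^{d+1}$. They come from the representation theory of $SL_2=SL_2(\K)$.

Homogenization identifies $P_a$ with the $SL_2$-module of binary forms of degree $a$. The translations act through unipotent matrices, so every map of $SL_2$-modules is a map of $G$-modules. All $SL_2$-modules below are rational and finite-dimensional. Such a module is \textit{tilting} if both it and its dual have filtrations with quotients among the $P_a$. We write $M^{[1]}$ for the Frobenius twist of $M$, and $L(\lambda)$ for the simple module of highest weight $\lambda\ge0$. The character of $P_{n-1}$ is $\chi_n=(z^n-z^{-n})/(z-z^{-1})$.

We use the following known results. See \cite[II.3, II.4 and II.E]{Ja} and \cite{Do} for (1)--(3), and \cite{Do,TW} for (4). Part (4) is needed only for Theorem \ref{count}.

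\begin{theorem}\label{tilting}
The following hold for $SL_2$.
\begin{enumerate}
\item Direct sums and tensor products of tilting modules are tilting. Every extension of a tilting module by a tilting module splits.
\item For $0\le a\le p-1$, the module $P_a$ is simple and tilting, and $L(a+p\lambda)\cong P_a\otimes L(\lambda)^{[1]}$. Moreover, $L(p^r-1)\cong P_{p^r-1}$ for all $r\ge0$.
\item If $T$ is tilting, then so is $P_{p-1}\otimes T^{[1]}$.
\item Every tilting module is a direct sum of indecomposable tilting modules $T(n-1)$, $n\ge1$. If $n=n_jp^j+\dots+n_0$ in base $p$ with $n_j\ne0$, then the character of $T(n-1)$ is the sum of $\chi_{n'}$ over the distinct integers
$$n'=n_jp^j\pm n_{j-1}p^{j-1}\pm\dots\pm n_0.$$
\end{enumerate}
\end{theorem}

Put
$$S=P_{p^{k-1}-1}.$$
For a subgroup $G'\subset G$ of index $p$, restricting polynomials to $G'$ identifies $S$ with the functions on $G'$. So $S$ is free over $G'$. It is not free over $G$, because its dimension is $q/p$.

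The first assertion below is known from the work of Benson, Etingof and Ostrik \cite{BEO}, and we include its short proof. If $q$ is prime, then $S$ is trivial and the second assertion is part of the Clebsch--Gordan decomposition.

\begin{proposition}\label{split}
If all weights of an $SL_2$-module $M$ are at most $q-1$, then $S\otimes M$ is tilting. Consequently, if $a,b\ge1$ and $a+b\le q-1$, then multiplication by $x-y$,
$$S\otimes P_{a-1}\otimes P_{b-1}\longrightarrow S\otimes P_a\otimes P_b,$$
has a $G$-linear left inverse. Here $x$ and $y$ are the variables of the last two factors.
\end{proposition}

\begin{proof}
Write $S_r=L(p^r-1)$, so that $S=S_{k-1}$. We show by induction on $r$ that $S_r\otimes L(\lambda)$ is tilting for $\lambda<p^{r+1}$. For $r=0$ this is part (2) of Theorem \ref{tilting}. For $r\ge1$, write $\lambda=\lambda_0+p\lambda'$ with $0\le\lambda_0<p$. Part (2) gives
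$$S_r\otimes L(\lambda)\cong P_{\lambda_0}\otimes P_{p-1}\otimes\big(S_{r-1}\otimes L(\lambda')\big)^{[1]},$$
which is tilting by induction and parts (3) and (1). The first assertion follows from part (1), applied along a composition series of $M$.

The homogenization of $x-y$ is the determinant of two vectors, which is $SL_2$-invariant. So multiplication by $x-y$ gives an exact sequence of $SL_2$-modules
$$0\to P_{a-1}\otimes P_{b-1}\to P_a\otimes P_b\to Q\to0.$$
All weights in it are at most $a+b\le q-1$. After tensoring with $S$ the two outer terms are tilting, so the sequence splits.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\ba$ be the degree sequence of $H$. The hypothesis, applied to stars, gives $a_v\le q-2$ for every $v$. Consider the graph polynomial
$$\alpha_H=\prod_{uv\in E(H),\ u<v}(x_u-x_v)\in P_\ba.$$
It is $G$-invariant, and it vanishes at every coloring that is not proper.

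We claim that the map
\begin{equation}\label{eq}
S\to S\otimes P_\ba,\qquad s\mapsto s\otimes\alpha_H,
\end{equation}
has a $G$-linear left inverse. We use induction on the number of edges. With no edges the map is the identity. Otherwise choose an edge $uv$ with $a_u+a_v\le q-1$. The graph $H-uv$ also satisfies the hypothesis. Up to sign, the map \eqref{eq} is the corresponding map for $H-uv$ followed by multiplication by $x_u-x_v$. The first has a left inverse by induction. The second is the map of Proposition \ref{split} tensored with the identity on the other factors, so it has one too. This proves the claim.

Let $\rho:S\otimes P_\ba\to S$ be such a left inverse, and define
$$\tau:P_\ba\to\End_\K(S),\qquad \tau(\alpha)(s)=\rho(s\otimes\alpha).$$
Then $\tau$ is $G$-linear and $\tau(\alpha_H)=\mathrm{id}_S$.

Suppose that some continuous map $f$ has no proper Tverberg coloring. Then $\alpha_H$ vanishes at all Tverberg colorings for $f$, and Theorem \ref{localization} gives $e^{d+1}\cdot\alpha_H=0$. Applying $\tau$, we get
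$$e^{d+1}\cdot\mathrm{id}_S=0\quad\text{in }H^{N-1}(G;\End_\K(S)).$$
The module $\End_\K(S)=S\otimes S^*$ is free over every subgroup of index $p$. By Proposition \ref{periodic}, $\mathrm{id}_S$ is a norm. By Higman's criterion \cite{Be}, a module whose identity map is a norm is projective. So $S$ is free over $G$, which is impossible since $\dim S=q/p$.
\end{proof}

The link with strong colorings is Sierksma's configuration. Divide the vertices of $\sigma$ into sets $V_0,\dots,V_d$ of size $q-1$ and one further vertex $w$. Let $f_0$ be the affine map that sends $V_i$ to the $i$-th vertex of a $d$-simplex in $\R^d$ and sends $w$ to its barycenter.

\begin{proposition}\label{clusters}
A coloring $\gamma$ is a Tverberg coloring for $f_0$ if and only if it maps each $V_i$ bijectively onto $G\setminus\{\gamma(w)\}$. In particular, $f_0$ has $((q-1)!)^d$ Tverberg partitions, and no Tverberg graph contains $K_{a,b}$ with $a+b=q$ and $a,b\ge1$.
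\end{proposition}

\begin{proof}
The condition is sufficient, because the barycenter is then a common point. Conversely, let $y$ be a common point, and let $I$ be the set of its positive barycentric coordinates. For $i\in I$, each of the $q-1$ color classes avoiding $w$ must meet $V_i$. So these classes use up $V_i$, one vertex each. The class of $w$ then meets no $V_i$ with $i\in I$, and it can produce $y$ only by giving positive weight to $w$. Hence $I=\{0,\dots,d\}$, and the condition holds.

There are $q\,((q-1)!)^{d+1}$ such colorings, and each partition arises from $q!$ of them. Finally, place the two sides of $K_{a,b}$ in $V_0$ and $V_1$. A proper Tverberg coloring would give them $a+b=q$ distinct colors, all different from $\gamma(w)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{strong}]
Let the vertices of the graph be partitioned into sets of size at most $q-1$. By adding isolated vertices, we may assume that the sets are $V_0,\dots,V_d$ with $d\ge1$ and $|V_i|=q-1$. Add one more isolated vertex $w$. Theorem \ref{main} gives a proper Tverberg coloring for $f_0$. By Proposition \ref{clusters}, its restriction to the original graph uses at most $q-1$ colors and is injective on each $V_i$.

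The numbers $3,5,7,9,11,13$ are prime powers, which covers $\Delta\le6$. In general there is a prime $q$ with $2\Delta<q\le2\Delta+O(\Delta^{0.525})$, by \cite{BHP}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
Let $L=P_{\kappa-1}$. By Theorem \ref{tilting}(4), the module $T(\kappa-1)$ has character $\chi_\kappa$, so it is isomorphic to $L$. Let $\nu$ be the largest odd integer not exceeding $N$. Put $X=L^{\otimes\nu}$, which is $P_\ba$ with $a_v=\kappa-1$ for $v\le\nu$ and $a_v=0$ otherwise. The module $X$ is tilting.

We first find the multiplicity $m$ of $L$ as a direct summand of $X$. For a character $\chi$, set
$$\ell(\chi)=\frac2q\sum_{j=1}^{q-1}\chi(\zeta^j)\sin\frac{\pi j}{q}\sin\frac{\pi j\kappa}{q},\qquad \zeta=\exp(\pi i/q).$$
We have $\chi_n(\zeta^j)=\sin(\pi jn/q)/\sin(\pi j/q)$. By the orthogonality of sines, $\ell(\chi_n)=\delta_{n,\kappa}$ for $1\le n\le q-1$. We claim that $\ell$ takes the value $\delta_{n,\kappa}$ on the character of $T(n-1)$ for every $n\ge1$.

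If $n<q$, then all the integers $n'$ in Theorem \ref{tilting}(4) lie between $1$ and $q-1$, and they have the same $p$-adic valuation as $n$. So $n'=\kappa$ forces $n$ to have a single nonzero digit, and then $n=\kappa$. If $n\ge q$, reverse the signs of the lowest $k$ digits. This pairs $n'=Aq+B$ with $Aq-B$, and it fixes only multiples of $q$. Both $\chi_{Aq+B}+\chi_{Aq-B}$ and $\chi_{Aq}$ vanish at each $\zeta^j$. The claim follows.

Hence
$$m=\ell(\chi_\kappa^{\,\nu})=\frac2q\sum_{j=1}^{q-1}\frac{\sin^{\nu+1}(\pi j\kappa/q)}{\sin^{\nu-1}(\pi j/q)}.$$
All terms are nonnegative, since $\nu$ is odd. Also $\sin(\pi\kappa/q)\ge\sqrt3/2$, which gives $\beta>q/4$, and $\beta\ge1$. Keeping only the term $j=1$, we obtain
$$m\ge\frac{3}{2q}\,\beta^{\nu-1}\ge\frac{\beta^{N-2}}{q}.$$

Let $U\subset X^G$ be the $m$-dimensional space spanned by the constants in the $m$ summands $L$. The only norm in $L$ is zero, because $\sum_{g\in G}g^i=0$ for $0\le i\le q-2$. So no nonzero element of $U$ is a norm in $X$. Moreover, $X$ is free over every subgroup $G'$ of index $p$. Indeed, $h=\prod_{g\in G'}(x-g)$ is $G'$-invariant, and $L$ is the direct sum of the free $G'$-modules $h^iS$ for $0\le i<\lfloor p/2\rfloor$.

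Let $t$ be the number of Tverberg partitions of $f$. The Tverberg colorings form $(q-1)!\,t$ orbits under $G$, and vanishing on one orbit is one linear condition on $U$. If $(q-1)!\,t<m$, then some nonzero $\alpha\in U$ vanishes at all Tverberg colorings. By Theorem \ref{localization} and Proposition \ref{periodic}, $\alpha$ is a norm, a contradiction. Therefore
$$t\ge\frac{m}{(q-1)!}\ge\frac{\beta^{N-2}}{q!}.$$
The logarithm of this bound is at least $dq\log q-O(dq)$. Together with the map $f_0$ of Proposition \ref{clusters}, this proves the last assertion.
\end{proof}

\end{document}
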